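\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\lap}{\lessapprox}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cL}{{\mathcal L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\title{An Onsager theorem with prescribed pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The pressure of an incompressible Euler flow is twice as regular as its velocity. We take up the converse question of which functions are pressures. On the three-dimensional torus we show that, for $0<s<\frac13$, every function of class $C^\beta$ in space and time with $\beta>\frac{2s}{1-s}$ is the pressure of a weak solution of class $C^s$. We also obtain nonzero flows of this regularity with compact support in time and zero pressure. Both exponents are sharp up to the end-points. For a given smooth pressure, existence always holds and uniqueness always fails below $\frac13$, whereas above $\frac13$ uniqueness always holds and existence can fail. The proof rests on a way of exchanging one family of Mikado flows for another without ever switching the oscillations off.
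\end{abstract}
\maketitle

\section{Introduction}
On the torus $\T^3=(\R/2\pi\Z)^3$, the velocity $u$ and the pressure $p$ of an ideal incompressible fluid satisfy
\begin{align}\label{euler}
\begin{cases}
\partial_t u+\dv(u\otimes u)+\nabla p=0,\qquad (t,x)\in[0,1]\times\T^3,\\
\dv u=0.
\end{cases}
\end{align}
By a solution we mean a continuous pair $(u,p)$ which satisfies \eqref{euler} in the sense of distributions. We write $\langle f\rangle$ for the spatial mean of $f$, and we always normalise pressures by $\langle p\rangle=0$. At each time the pressure is then determined by
\begin{align}\label{poisson}
-\Delta p=\dv\dv(u\otimes u).
\end{align}
Li and Zhang \cite{LZ} proved optimal estimates for \eqref{poisson} in Sobolev, Besov and Hardy spaces. In the H\"older scale they say that a velocity of order $s$ has a pressure of order $2s$. See also \cite{I23}, and \cite{DLS} for bounded domains. Such estimates take the flow as given. They do not tell us which functions occur as pressures of Euler flows, or how much the pressure knows about the flow.

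To answer these questions one has to solve \eqref{euler} with $p$ \emph{prescribed}. This is a system of four equations for three unknowns. In a smooth solution the particles follow Newton's law in the potential $p$, and their motion must in addition preserve volume. As we shall see, this can be impossible even for smooth $p$. Our main result is that the obstruction disappears below the Onsager exponent.

\begin{thm}[Prescribed pressure]\label{t1}
Let $0<s<\frac13$ and $\beta>\frac{2s}{1-s}$. Let $p\in C^\beta([0,1]\times\T^3)$ have zero spatial mean. Let $e$ be a continuous function with $e(t)>3\max_x p(t,x)$, and let $\eps>0$. Then there exists $u\in C^s([0,1]\times\T^3)$ such that $(u,p)$ solves \eqref{euler} and
\begin{align*}
\bigl|\langle|u(t)|^2\rangle-e(t)\bigr|<\eps,\qquad 0\le t\le1.
\end{align*}
Moreover there are two distinct such velocities which coincide for $0\le t\le\frac14$.
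\end{thm}

\begin{rem*}
In particular, for every $s<\frac13$, every Lipschitz function with zero mean is the pressure of a $C^s$ flow which does not conserve energy.
\end{rem*}

When the pressure vanishes, the flow can start from rest and return to rest.

\begin{thm}[Zero pressure]\label{t2}
For every $0<s<\frac13$ there exists a nonzero $u\in C^s(\R\times\T^3)$, with compact support in time, such that
\begin{align*}
\partial_tu+\dv(u\otimes u)=0,\qquad \dv u=0.
\end{align*}
\end{thm}

\begin{rem*}
Together with the density $\rho\equiv1$, this velocity also solves the isentropic compressible Euler equations for every pressure law, including pressureless gas dynamics.
\end{rem*}

Above the exponent $\frac13$ the classical picture is restored.

\begin{thm}[Rigidity]\label{t3}
Let $s>\frac13$ and let $(u,p)$ solve \eqref{euler} with $u\in L^\infty_tC^s_x$. Assume that $\nabla p$ is continuous, and Lipschitz in $x$ uniformly in $t$. Define $X(t,y)$ by
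\begin{align}\label{newton}
\ddot X=-\nabla p(t,X),\qquad X(0,y)=y,\qquad \dot X(0,y)=u(0,y).
\end{align}
Then $X(t,\cdot)$ maps $\T^3$ onto itself, preserves the Lebesgue measure, and satisfies $u(t,X)=\dot X$. In particular $u$ is determined by $u(0)$ and $p$.
\end{thm}

Neither exponent in Theorem \ref{t1} can be improved. The counterexamples are smooth in space, so the estimates for \eqref{poisson} do not detect them.

\begin{thm}[Counterexamples]\label{t4}
Suppose that $(u,p)$ solves \eqref{euler} with $u\in L^\infty_tC^s_x$ and $p=g(t)\cos x_1$.
\begin{enumerate}
\item If $0<s<\frac13$, then $g\in C^{\frac{2s}{1-s}}([0,1])$.
\item If $s>\frac13$ and $g=0$ on $[0,\frac12]$, then $g\equiv0$.
\end{enumerate}
Thus Theorem \ref{t1} fails for $\beta<\frac{2s}{1-s}$, and for $s>\frac13$ it fails even for smooth $p$.
\end{thm}

For the Euler equations with a given smooth pressure, $\frac13$ is therefore the threshold for both existence and uniqueness.

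When the pressure is an unknown, energy is conserved for $s>\frac13$ by Constantin, E and Titi \cite{CET}. Isett \cite{I18} proved that it need not be for $s<\frac13$, completing the programme started by De Lellis and Sz\'ekelyhidi \cite{DS13}. Prescribed energy profiles were obtained in \cite{BDSV}, and the planar case in \cite{GR}. In these works the pressure is an output of the construction. Bounded solutions with prescribed pressure go back to \cite{DS10}. The closest H\"older results known to us concern the compressible system. There Giri and Kwon \cite{GK} constructed entropy solutions with smooth density, hence smooth pressure, and with momentum in $C^s$ for $s<\frac17$. Mao and Qu \cite{MQ} recently obtained an Onsager-type theorem for that system. We use neither result.

Let us explain the new difficulty. To reach the exponent $\frac13$ one uses oscillations which are transported by the coarse flow. The flow deforms them, so they have to be renewed. Old and new oscillations must not interact, and the schemes of \cite{I18,BDSV,GR} achieve this by separating them in time. In the pause the pressure is whatever \eqref{poisson} makes it. If $p$ is prescribed, then \eqref{poisson} is a constraint at every instant and no pause is allowed. We get around this by two observations.

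First, two families of Mikado tubes can coexist if both are tangent to one material foliation, since they can be placed on different leaves. This allows us to renew two of the three Lagrangian coordinates while keeping the third. Second, if the leaves are suitably curved, every stress has the same double divergence as a stress tangent to them (Lemma \ref{tangent}). A correction of the coarse velocity then makes the stress tangential, to any given order, at the moment of the exchange. Alternating between two foliations renews all three coordinates.

The other tools are known. They are the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DaS}, Isett's gluing in the form given in \cite{BDSV}, and the smoothness of Euler flows along trajectories \cite{Ch,I23}. We leave open the end-points $s=\frac13$ and $\beta=\frac{2s}{1-s}$, as well as the planar case. The energy is prescribed only approximately, and we make no claim about the local energy inequality.

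Section 2 fixes notation and proves the auxiliary lemmas. Theorems \ref{t1} and \ref{t2} are proved in Section 3, and Theorems \ref{t3} and \ref{t4} in Section 4.

\section{Preliminaries}
Each stage of the iteration will be rescaled to the torus $\T_L=(\R/2\pi L\Z)^3$, where $L$ is a large integer. We write $\|f\|$ for the supremum norm in space and time, and $\|f\|_\gamma$ for the inhomogeneous spatial H\"older norm. Our convention for gradients is $(\nabla v)_{jk}=\partial_kv_j$.

As usual $A\lsm B$ means $A\le CB$. We write $A\lap B$ if for every $\eps>0$ one has $A\le C_\eps L^\eps B$. The constants may depend on fixed parameters and on the number of derivatives taken. They never depend on $L$, on the time, or on the particular fields satisfying our hypotheses. If $A\lap1$, then $A\le K$ for the number $K=\inf_\eps C_\eps L^\eps$, which depends only on $L$ and satisfies $K\lap1$. All the large constants and short times below are chosen in this way.

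Let $v$ be smooth and divergence free, and put $D_t=\partial_t+v\cdot\nabla$. We call a function $f$ \emph{tame} (with respect to $v$) if
\begin{align*}
\|\nabla^kD_t^mf\|\lap1\qquad\text{for all }k,m\ge0.
\end{align*}
We call $v$ a \emph{tame flow} if $\nabla v$ is tame. No bound on $v$ itself is required. For a tame flow the following facts follow from the chain rule and $[D_t,\partial_k]=-\partial_kv\cdot\nabla$.
\begin{itemize}
\item Sums, products and derivatives of tame functions are tame. So is $\sqrt f$ if $f\ge1$ is tame.
\item If $z$ is tame and divergence free, then $v+z$ is a tame flow, and it has the same tame functions as $v$.
\item Let $D_tf=0$ on an interval $J\ni t_0$ with $|J|\,\|\nabla v\|\lsm1$. If $\|\nabla^kf(t_0)\|\lap1$ for all $k\ge1$, then $\nabla f$ is tame on $J$. If also $\|f(t_0)\|\lap1$, then $f$ is tame.
\end{itemize}

\begin{lem}\label{interp}
Let $f$ be defined on a time interval of length $\tau\gtrapprox1$. Suppose that $\|f\|\lap1$ and that $L^{-2}f$ is tame. Then $f$ is tame.
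\end{lem}
\begin{proof}
The Landau--Kolmogorov inequality along each trajectory of $v$ gives, for $M>m$,
\begin{align*}
\|D_t^mf\|\lsm\tau^{-m}\|f\|+\|f\|^{1-\frac mM}\|D_t^Mf\|^{\frac mM}\lap L^{\frac{2m}M}.
\end{align*}
Since $M$ is arbitrary, $\|D_t^mf\|\lap1$. The same interpolation in space bounds $\nabla^kD_t^mf$.
\end{proof}

By a \emph{multiplier of order $-\mu$} we mean a Fourier multiplier on $\T_L$ whose symbol is smooth and homogeneous of degree $-\mu$ away from the origin, and is zero at the origin.

\begin{lem}\label{mult}
Let $\cT$ be a multiplier of order $-\mu$, where $\mu\in\{0,1,2\}$.
\begin{enumerate}
\item If $\mu>0$, then $\|\cT f\|\lsm L^\mu\|f\|$. If $\mu=0$, then for all $A>0$ and $k\ge0$,
\begin{align*}
\|\cT f\|\lsm\log L\,\|f\|+L^{-A}\|\nabla f\|,\qquad
\|\cT f\|_{k+\frac12}\lsm\log L\,\|f\|_{k+\frac12}.
\end{align*}
\item If $v$ is a tame flow and $f$ is tame, then $L^{-\mu}\cT f$ is tame. The bound on $\nabla^kD_t^m\cT f$ uses at most $m$ material derivatives of $f$ and at most $m-1$ of $\nabla v$.
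\end{enumerate}
\end{lem}
\begin{proof}
Take a Littlewood--Paley decomposition $\cT=\sum_r\cT_r$ over dyadic lengths $r\lsm L$. Here $\cT_r$ is convolution on $\R^3$ with $\Gamma_r=r^{\mu-3}\Gamma(\cdot/r)$, and $\Gamma$ is a Schwartz function of mean zero. Thus $\|\cT_rf\|\lsm r^\mu\|f\|$. If $\mu=0$, we also have $\|\cT_rf\|\lsm r\|\nabla f\|$ and $\|\cT_rf\|\lsm r^{1/2}\|f\|_{1/2}$. Summing in $r$, and using the scale-invariant Schauder estimate for the H\"older seminorm, we obtain (1).

Since $\dv v=0$, for any $F(t,x,x')$ decaying in $x-x'$ we have
\begin{align*}
D_t\int F\,dx'=\int\bigl(\partial_t+v(x)\cdot\nabla_x+v(x')\cdot\nabla_{x'}\bigr)F\,dx'.
\end{align*}
Hence $D_t^m\cT_rf(x)$ is a finite sum of terms
\begin{align*}
\int\nabla^n\Gamma_r(x-x')\prod_{i=1}^n\bigl(D_t^{m_i}v(x)-D_t^{m_i}v(x')\bigr)\,D_t^{m_0}f(x')\,dx',
\end{align*}
with $m_0+\sum_{i=1}^n(m_i+1)=m$. Each is bounded by $Cr^\mu\|D_t^{m_0}f\|\prod_i\|\nabla D_t^{m_i}v\|$. After the substitution $x'=x-y$, spatial derivatives fall on $v$ and $f$ only, and are estimated in the same way. It remains to sum in $r$. If $\mu=0$, there are $O(\log L)$ terms with $r\ge1$. For the terms with $r<1$ we write $\cT$ as a multiplier of order $-1$ applied to $\nabla f$.
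\end{proof}

As in \cite{DS13} we need an inverse of the divergence. For a vector field $f$ put
\begin{align*}
\cR f=\nabla\Delta^{-1}f+(\nabla\Delta^{-1}f)^T-(\dv\Delta^{-1}f)I.
\end{align*}
This is a multiplier of order $-1$ with symmetric values, and $\dv\cR f=f-\langle f\rangle$. The next lemma is the usual stationary phase estimate.

\begin{lem}\label{osc}
Let $b>0$ and $\lambda=\lceil L^b\rceil$. Let $\Phi(x)-x$ be periodic on $\T_L$, with $\|\nabla\Phi-I\|\le\frac12$. Suppose that $\|\nabla^k\nabla\Phi\|+\|\nabla^kF\|\lap1$ for all $k\ge0$. If $g\in C^\infty(\T^3)$ is a fixed function of mean zero, then
\begin{align*}
\|\cR(F\,g(\lambda\Phi))\|\lap\lambda^{-1}.
\end{align*}
\end{lem}
\begin{proof}
The functions $g_j=\partial_j\Delta^{-1}g$ have mean zero, and
\begin{align*}
g(\lambda\Phi)=\lambda^{-1}\sum_{j,k}\bigl((\nabla\Phi)^{-1}\bigr)_{kj}\,\partial_k[g_j(\lambda\Phi)].
\end{align*}
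Using this $M$ times we get $Fg(\lambda\Phi)=\dv H+h$, where $\|H\|\lap\lambda^{-1}$, $\|\nabla H\|\lap1$ and $\|h\|\lap\lambda^{-M}$. Apply Lemma \ref{mult}(1) to $\cR\dv H$ and $\cR h$, with $A=b$ and $M$ large.
\end{proof}

We record two identities, valid for divergence-free $v$ and any vector field $\psi$:
\begin{align}\label{curlid}
D_t\curl\psi=\curl D_t\psi+\dv B_1(\nabla v,\psi),\qquad
(\curl\psi\cdot\nabla)v=\dv B_2(\nabla v,\psi).
\end{align}
Here $(B_1)_{il}=-\sum_{j,k}\epsilon_{ijk}\partial_jv_l\,\psi_k$, and the $i$-th row of $B_2$ is $\psi\times\nabla v_i$. We use only that $B_1$ and $B_2$ are bilinear.

We come to the geometric ingredients. Let
\begin{align*}
\Xi=\{e_1,\ e_2,\ e_3,\ e_1+e_2,\ e_1+e_3,\ e_2+e_3\},\qquad S^0=\sum_{\xi\in\Xi}\xi\otimes\xi.
\end{align*}
The six matrices $\xi\otimes\xi$ form a basis of the symmetric matrices. Let $\eps_0>0$ be a small absolute constant, to be fixed in Section 3. Our two foliations are the level sets of
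\begin{align*}
\Theta^\nu(x)=x_\nu-\eps_0\sum_{j\ne\nu}\cos x_j,\qquad\nu=1,2.
\end{align*}

\begin{lem}[Tangential stresses]\label{tangent}
Let $\nu\in\{1,2\}$. There is a linear differential operator $\cL^\nu$ on symmetric matrix fields, with smooth $2\pi$-periodic coefficients, such that for every smooth $E$,
\begin{align*}
(\cL^\nu E)\nabla\Theta^\nu=0,\qquad\dv\dv(\cL^\nu E-E)=0.
\end{align*}
There is also a smooth $2\pi$-periodic symmetric field $S^\nu$ with
\begin{align*}
S^\nu\nabla\Theta^\nu=0,\qquad\dv\dv S^\nu=0,\qquad
\Bigl|S^\nu-\sum_{\xi\in\Xi,\ \xi_\nu=0}\xi\otimes\xi\Bigr|\le C\eps_0,
\end{align*}
where $C$ is an absolute constant.
\end{lem}
\begin{proof}
Relabel the coordinates so that $\Theta^\nu=x_3-h$, with $h=\eps_0(\cos x_1+\cos x_2)$. The fields $Z_j=e_j+\partial_jh\,e_3$, $j=1,2$, span the tangent planes. As derivations they commute with each other and with $\partial_3$. Given a test function $\varphi$, put $g=\partial_3\varphi$ and $H_{jk}=\nabla^2\varphi(Z_j,Z_k)$. Then
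\begin{align*}
H_{12}=Z_1Z_2\varphi,\qquad H_{jj}=Z_j^2\varphi+\eps_0\cos x_j\,g.
\end{align*}
Call an expression in $\varphi$ \emph{known} if it is obtained from $(H_{jk})$ by a linear differential operator with smooth periodic coefficients. If $\cos x_1\,f$ and $Z_1f$ are known, then so is
\begin{align*}
f=\cos x_1\,(\cos x_1\,f)+\sin x_1\,\bigl(\cos x_1\,Z_1f-Z_1(\cos x_1\,f)\bigr).
\end{align*}
Now
\begin{align*}
Z_2H_{11}-Z_1H_{12}=\eps_0\cos x_1\,Z_2g,\qquad\partial_3H_{12}=Z_1Z_2g.
\end{align*}
Thus $Z_2g$ is known, and by symmetry so is $Z_1g$. Next,
\begin{align*}
\partial_3H_{11}-Z_1(Z_1g)=\eps_0\cos x_1\,\partial_3g,\qquad Z_1\partial_3g=\partial_3(Z_1g),
\end{align*}
so $\partial_3g$ is known. Since $Z_jg=\nabla^2\varphi(Z_j,e_3)$ and $\partial_3g=\nabla^2\varphi(e_3,e_3)$, the whole Hessian is known. In other words $\nabla^2\varphi=\mathcal M(H)$ for a differential operator $\mathcal M$ from symmetric $2\times2$ fields to symmetric $3\times3$ fields. Let $\mathcal M^*$ be its formal adjoint and set
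\begin{align*}
\cL^\nu E=\sum_{j,k=1}^2(\mathcal M^*E)_{jk}\,Z_j\otimes Z_k.
\end{align*}
This field is tangential, and $\int\cL^\nu E:\nabla^2\varphi=\int E:\nabla^2\varphi$ for all $\varphi$.

Finally take $S^\nu=Z_1\otimes Z_1+Z_2\otimes Z_2+(Z_1+Z_2)\otimes(Z_1+Z_2)$. It is independent of $x_3$ and its upper $2\times2$ block is constant. Hence $\dv\dv S^\nu=0$.
\end{proof}

\begin{rem*}
The leaves have to be curved. For the planes $x_3=\text{const}$, a nonconstant stress $f(x_3)e_3\otimes e_3$ has no periodic tangential representative. Inverting an underdetermined operator by differentiating its adjoint is an idea from Gromov \cite[\S2.3.8]{G}.
\end{rem*}

We shall use Mikado flows \cite{DaS} with one additional property. For each $\xi\in\Xi$ choose two closed lines in $\T^3$ with direction $\xi$, indexed by $i\in\Z/2\Z$. For a generic choice the twelve lines are disjoint, and for $\nu=1,2$ those with $\xi_\nu=0$ lie in distinct planes $y_\nu=\text{const}$. Choose smooth functions $\phi_{i,\xi}$ supported in thin tubes around these lines, such that
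\begin{align*}
\xi\cdot\nabla\phi_{i,\xi}=0,\qquad\langle\phi_{i,\xi}\rangle=0,\qquad\langle\phi_{i,\xi}^2\rangle=1.
\end{align*}
We take the tubes so thin that:
\begin{itemize}
\item[(M1)] the twelve supports are disjoint;
\item[(M2)] for $\nu=1,2$, the supports with $\xi_\nu=0$ have disjoint projections to the $y_\nu$-axis.
\end{itemize}
Let $U_{i,\xi}$ be a smooth periodic field of mean zero with $\curl U_{i,\xi}=\phi_{i,\xi}\,\xi$.

\section{Prescribing the pressure}
We call $(v,R)$ a \emph{pair with pressure $p$} if $v$ is smooth, $R$ is continuous and symmetric, and
\begin{align}\label{ER}
\partial_tv+\dv(v\otimes v+R)+\nabla p=0,\qquad\dv v=0.
\end{align}
The stress $R$ is not assumed to be trace-free. The pair is \emph{tame} if $v$ is a tame flow and $R$ is tame. One stage of the iteration is as follows.

\begin{prop}\label{stage}
Fix $b>0$, an integer $N\ge1$ and constants $C_{j,k}$. Let $L$ be sufficiently large in terms of these, and let $V\ge1$. Let $p$ be smooth on $\R\times\T_L$, with $\langle p\rangle=0$ and
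\begin{align}\label{phyp}
\|\partial_t^j\nabla^kp\|\le C_{j,k}V^{-k},\qquad j+k\ge1.
\end{align}
Let $(v,R)$ be a pair with pressure $p$ such that
\begin{align}\label{vhyp}
\|v\|\le V,\qquad\|\nabla v\|\le1,\qquad\|R\|\le2.
\end{align}
Then there is a pair $(v',R')$ with the same pressure such that, uniformly in $V$,
\begin{align}\label{concl}
\|v'-v\|\lap1,\qquad\|\nabla v'\|\lap L^b,\qquad\|R'\|\lap L^{-\frac{bN}{N+1}}.
\end{align}
For fixed $p$, the field $v'(t)$ depends only on the restriction of $v$ to $[t-1,t+1]$. If $p=0$ and $v=0$ for $|t|\ge T$, one can instead arrange that $v'=0$ for $|t|\ge T+1$.
\end{prop}

The proof needs two preparations. The first gains regularity along the flow.

\begin{lem}\label{glue}
Under \eqref{phyp} and \eqref{vhyp} there is a tame pair $(\bar v,\bar R)$ with pressure $p$ such that $\|\bar v-v\|\lsm1$.
\end{lem}
\begin{proof}
Step 1: Mollification. Let $\eta$ be a standard spatial mollifier of unit radius. Put
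\begin{align*}
v_1=v*\eta,\qquad R_1=R*\eta+(v\otimes v)*\eta-v_1\otimes v_1+(p*\eta-p)I.
\end{align*}
This is a pair with pressure $p$, and $\|v_1-v\|\lsm1$. The expression $(v\otimes v)*\eta-v_1\otimes v_1$ is unchanged when a constant is subtracted from $v$. Hence $\nabla v_1$, $R_1$ and all their spatial derivatives are $O(1)$.

Step 2: Exact solutions. Let $\tau_0=(\log L)^{-2}$ and $s_i=i\tau_0$. Let $(u_i,P_i)$ be the smooth solution of the Euler equations with $u_i(s_i)=v_1(s_i)$ and $\langle P_i\rangle=0$. It exists as long as $\nabla u_i$ stays bounded. We drop the index for now, and take $D_t$ along $u$. Then
\begin{align}\label{gradu}
D_t\nabla u=-(\nabla u)^2-\nabla^2P,\qquad P=(-\Delta)^{-1}\tr(\nabla u)^2.
\end{align}
By Lemma \ref{mult}(1) and the standard transport and product estimates,
\begin{align*}
\|\nabla u(t)\|_{k+\frac12}\lsm1+\log L\,\Bigl|\int_{s_i}^t\|\nabla u\|_{\frac12}\|\nabla u\|_{k+\frac12}\,dt'\Bigr|.
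\end{align*}
Since $\tau_0\log L\to0$, the solution exists for $|t-s_i|\le\tau_0$, and $\|\nabla u\|_{k+\frac12}\lsm1$ there for every $k$. By \eqref{gradu}, Lemma \ref{mult}(2) and induction on the number of material derivatives, $u$ is a tame flow. It follows that $\nabla^2P$ and $L^{-2}P$ are tame.

Step 3: Comparison with the given pressure. Put $\pi=P-p$. The field $u-v_1$ has mean zero, so $u-v_1=\curl\psi$ with $\dv\psi=0$ and $\langle\psi\rangle=0$. Subtracting the two equations and using \eqref{curlid}, we get
\begin{align*}
\curl D_t\psi+\nabla\pi=\dv\bigl(R_1-B_1(\nabla u,\psi)-B_2(\nabla v_1,\psi)\bigr).
\end{align*}
Also $\dv D_t\psi=\dv\bigl((\psi\cdot\nabla)u\bigr)$ and $\langle D_t\psi\rangle=0$. Thus $D_t\psi$ and $\pi$ are multipliers of order zero applied to $R_1$ and to products of $\psi$ with $\nabla u$ and $\nabla v_1$. Consequently
\begin{align*}
\|D_t\psi\|_{\frac12}+\|\pi\|_{\frac12}\lsm\log L\,(1+\|\psi\|_{\frac12}).
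\end{align*}
As $\psi(s_i)=0$, Gronwall's inequality gives
\begin{align}\label{stab}
\|\psi\|_{\frac12}\lsm1,\qquad\|\pi\|_{\frac12}\lsm\log L.
\end{align}
Interpolating with the bounds on $\nabla(u-v_1)$ and $\nabla^2\pi$, we obtain $\|u-v_1\|\lsm1$ and $\|\nabla\pi\|\lap1$.

We claim that $\pi$ is tame. First, $\|\nabla P\|\lap1$, so $D_tu=-\nabla P$ is tame by Lemma \ref{interp}. Therefore $V^{-1}u$ is tame. When material derivatives of $p$ are expanded by the chain rule, each factor $u$ comes with one more spatial derivative on $p$. So \eqref{phyp} shows that $\nabla p$ and $D_tp$ are tame. Hence $L^{-2}\pi$ is tame, and the claim follows from \eqref{stab} and Lemma \ref{interp}.

Step 4: Gluing. On $[s_i,s_{i+1}]$ let $z=u_{i+1}-u_i$, and take $D_t$ along $u_{i+1}$. All spatial derivatives of $z$, including $z$ itself, are $O(1)$, and
\begin{align*}
D_tz=-(z\cdot\nabla)u_i-\nabla(\pi_{i+1}-\pi_i).
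\end{align*}
The material derivative along $u_i$ is $D_t-z\cdot\nabla$. So if the tame bounds hold for $z$ with up to $m$ material derivatives, they hold to the same order for $\nabla u_i$ and $\pi_i$, and the equation gives them for $D_t^{m+1}z$. Thus $z$ is tame. By \eqref{stab} and Lemma \ref{mult}, the field $\cR z=\cR\curl(\psi_{i+1}-\psi_i)$ is $O(\log L)$ and $L^{-1}\cR z$ is tame. By Lemma \ref{interp}, $\cR z$ is tame.

Let $\chi(t)$ be a cut-off on the scale $\tau_0$ which equals $1$ near $s_i$ and $0$ near $s_{i+1}$. On $[s_i,s_{i+1}]$ define
\begin{align*}
\bar v&=\chi u_i+(1-\chi)u_{i+1},\\
\bar R&=\bigl(\chi\pi_i+(1-\chi)\pi_{i+1}\bigr)I+\chi(1-\chi)\,z\otimes z+\chi'\cR z.
\end{align*}
A direct computation gives \eqref{ER}, and the pair is tame.
\end{proof}

The second preparation aligns the stress with a foliation. From now on tameness refers to $\bar v$. Given a tame vector field $\psi$ and a tame symmetric field $G$ with $\dv G=0$, put $z=\curl\psi$ and
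\begin{align}\label{modify}
\begin{split}
\tilde v&=\bar v+z,\\
\tilde R&=\bar R+G-\cR\curl(\partial_t+\bar v\cdot\nabla)\psi-\cR\dv(B_1+B_2)(\nabla\bar v,\psi)-z\otimes z.
\end{split}
\end{align}
By \eqref{curlid} and Lemma \ref{mult}, this is again a tame pair with pressure $p$.

\begin{lem}\label{align}
Let $t_0\in\R$, $\nu\in\{1,2\}$ and $0<K\lap1$. On an interval $|t-t_0|\le\tau_1$, with $\tau_1\gtrapprox1$ independent of $t_0$, one can choose $\psi$ and $G$ with the following property. If $\theta$ is transported by $\tilde v$ and $\theta(t_0)=\Theta^\nu$, then
\begin{align}\label{aligned}
\tilde R(t_0)=\cL^\nu\bar R(t_0)+KS^\nu,\qquad|\tilde R\,\nabla\theta|\lap|t-t_0|^N.
\end{align}
\end{lem}
\begin{proof}
We may take $t_0=0$. We start from $\psi=0$, $G=0$ and make $N$ corrections, indexed by $j=0,\dots,N-1$. At each one we shorten the interval so that its length times $\|\nabla\bar v\|+\|\nabla\tilde v\|$ is at most $1$. Its length remains $\gtrapprox1$.

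Let $Y(x)$ be symmetric, with $\dv\dv Y=0$ and $\|\nabla^kY\|\lap1$ for all $k\ge0$. The field $\psi_0=\Delta^{-1}\curl\dv Y$ obeys the same bounds, and $\curl\psi_0=-\dv Y$. Extend $Y$ and $\psi_0$ to fields $\hat Y$ and $\hat\psi$ whose components are transported by $\bar v$. The $j$-th correction is
\begin{align*}
\psi\mapsto\psi+\frac{t^{j+1}}{(j+1)!}\hat\psi,\qquad
G\mapsto G+\frac{t^j}{j!}\bigl(\hat Y-\cR\dv\hat Y\bigr).
\end{align*}
It preserves tameness and the condition $\dv G=0$. As smooth functions of $(t,x)$, the velocity $\tilde v$ changes by $O(t^{j+1})$ and $\nabla\theta$ changes by $O(t^{j+2})$. By \eqref{modify}, the stress $\tilde R$ changes by
\begin{align*}
\frac{t^j}{j!}\bigl(Y-\cR\dv Y-\cR\curl\psi_0\bigr)+O(t^{j+1})=\frac{t^j}{j!}Y+O(t^{j+1}).
\end{align*}

For $j=0$ take $Y=\cL^\nu\bar R(0)-\bar R(0)+KS^\nu$. By Lemma \ref{tangent} this is allowed, and it gives $\tilde R\nabla\theta=O(t)$. It also gives the first part of \eqref{aligned}, which the later corrections do not affect.

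Let $j\ge1$ and suppose that $\tilde R\nabla\theta=\frac{t^j}{j!}n(x)+O(t^{j+1})$. Since the lower time derivatives vanish identically at $t=0$, the field $n$ is the $j$-th \emph{material} derivative of $\tilde R\nabla\theta$ at $t=0$. Hence $\|\nabla^kn\|\lap1$ for all $k$. With $\omega=\nabla\Theta^\nu$ put
\begin{align*}
E=\frac{n\otimes\omega+\omega\otimes n}{|\omega|^2}-\frac{(n\cdot\omega)\,\omega\otimes\omega}{|\omega|^4},\qquad Y=\cL^\nu E-E.
\end{align*}
Then $\dv\dv Y=0$ and $Y\omega=-E\omega=-n$. After this correction $\tilde R\nabla\theta=O(t^{j+1})$.

At the end $\tilde R\nabla\theta$ is tame and vanishes to order $N$ at $t=0$. Taylor's formula along trajectories gives the second part of \eqref{aligned}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stage}]
Put $\lambda=\lceil L^b\rceil$ and $\tau_*=\lambda^{-1/(N+1)}$.

Step 1: The coarse flow. Take $(\bar v,\bar R)$ from Lemma \ref{glue}. Let $K\lap1$ be large, to be fixed in Step 2 in terms of $\|\cL^\nu\bar R\|$ only. For $\tau\le\tau_1$ let $t_i=i\tau$. Let $\nu(i)=1$ for even $i$ and $\nu(i)=2$ for odd $i$. Lemma \ref{align} at time $t_i$, with $\nu=\nu(i)$, gives fields $\psi_i$ and $G_i$.

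Let $\chi_i(t)$ be cut-offs on the scale $\tau$, equal to $1$ for $|t-t_i|\le\tau/4$ and supported in $|t-t_i|<\tau/2$. Define $(\tilde v,\tilde R)$ by \eqref{modify} with $\psi=\sum\chi_i\psi_i$ and $G=\sum\chi_iG_i$. The bound $\|\nabla\tilde v\|\lap1$ does not depend on $\tau$. So we can fix $\tau\gtrapprox1$ with
\begin{align*}
\tau\le\min(\tau_0,\tau_1),\qquad\tau\|\nabla\tilde v\|\le\eps_0.
\end{align*}
Then $(\tilde v,\tilde R)$ is a tame pair with pressure $p$, and $\|\tilde v-v\|\lap1$. It satisfies \eqref{aligned} for $|t-t_i|\le\tau/4$. For large $L$ we have $2\tau_*<\tau/4$. Below, $D_t$ is taken along $\tilde v$.

Step 2: Lagrangian charts. Let $D_t\theta_i=0$ with $\theta_i(t_i)=\Theta^{\nu(i)}$. On $[t_{i-1},t_{i+2}]$ define a map $\Phi_i$ by its components:
\begin{align*}
\Phi_i^{\nu(i)}=\theta_i,\qquad\Phi_i^{\nu(i+1)}=\theta_{i+1},\qquad D_t\Phi_i^3=0,\quad\Phi_i^3(t_i)=x_3.
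\end{align*}
The point of this definition is that \emph{$\Phi_{i-1}$ and $\Phi_i$ have the same $\nu(i)$-th component $\theta_i$}. The map $\Phi_i-x$ is periodic, $\nabla\Phi_i$ is tame, and $|\nabla\Phi_i-I|\le C\eps_0$ with an absolute constant $C$. Put
\begin{align*}
d_{i,\xi}=\adj(\nabla\Phi_i)\,\xi,\qquad\text{so that}\qquad(\nabla\Phi_i)\,d_{i,\xi}=\det(\nabla\Phi_i)\,\xi.
\end{align*}
We now fix $\eps_0$ so small that $|\nabla\Phi_i-I|\le\frac12$ and the following hold. The matrices $d_{i,\xi}\otimes d_{i,\xi}$, $\xi\in\Xi$, form a basis with uniformly bounded coordinate functionals. In this basis all coefficients of $S^0$ are at least $\frac12$, and the coefficients of $S^\nu$ with $\xi_\nu=0$ are at least $\frac12$. Write
\begin{align*}
S^0=\sum_\xi c_{i,\xi}\,d_{i,\xi}\otimes d_{i,\xi},\qquad\tilde R=\sum_\xi r_{i,\xi}\,d_{i,\xi}\otimes d_{i,\xi}.
\end{align*}
The coefficients are tame.

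Let $j\in\{i,i+1\}$. We call $\xi$ \emph{tangential at $t_j$} if $\xi_{\nu(j)}=0$, and \emph{transversal at $t_j$} otherwise. We have
\begin{align*}
\tilde R\,\nabla\theta_j=\det(\nabla\Phi_i)\sum_{\xi\text{ transversal}}r_{i,\xi}\,d_{i,\xi},
\end{align*}
and the three transversal vectors are linearly independent. By \eqref{aligned}, the transversal coefficients are therefore $\lap|t-t_j|^N$ near $t_j$. At $t=t_j$ the tangential coefficients are at least $\frac K2-C\|\cL^{\nu(j)}\bar R\|$. We fix $K$ so that this is at least $2$. Since $\tau_*$ is a negative power of $L$ and $|D_tr_{i,\xi}|\lap1$, we conclude that for $|t-t_j|\le2\tau_*$,
\begin{align}\label{coef}
|r_{i,\xi}|\lap\tau_*^N\quad(\xi\text{ transversal}),\qquad r_{i,\xi}\ge1\quad(\xi\text{ tangential}).
\end{align}

Step 3: Amplitudes. Choose smooth functions $\kappa(t)$ and $\zeta_i(t)$, with values in $[0,1]$ and derivatives $O(\tau_*^{-1})$, such that
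\begin{gather*}
\kappa=0\ \text{ if }\operatorname{dist}(t,\tau\Z)\le\tau_*,\qquad\kappa=1\ \text{ if }\operatorname{dist}(t,\tau\Z)\ge2\tau_*,\\
\sum_i\zeta_i^2=1,\qquad\operatorname{supp}\zeta_i\subset(t_i-\tau_*,\,t_{i+1}+\tau_*).
\end{gather*}
Fix $K'\lap1$ with $K'\ge2+2\sup|r_{i,\xi}|$. For $t\in\operatorname{supp}\zeta_i$ let $t_j$ be the nearer of $t_i$ and $t_{i+1}$, and define
\begin{align}\label{amp}
a_{i,\xi}=\begin{cases}
\zeta_i\,\kappa\,(K'c_{i,\xi}+r_{i,\xi})^{1/2},&\xi\text{ transversal at }t_j,\\
\zeta_i\,(K'\kappa^2c_{i,\xi}+r_{i,\xi})^{1/2},&\xi\text{ tangential at }t_j.
\end{cases}
\end{align}
The two formulas agree when $\kappa=1$. By \eqref{coef} and the choice of $K'$, the quantities under the square roots are at least $1$. So the amplitudes are smooth, and for all $k\ge0$,
\begin{align}\label{ampbd}
\|\nabla^ka_{i,\xi}\|\lap1,\qquad\|\nabla^kD_ta_{i,\xi}\|\lap\tau_*^{-1}.
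\end{align}
Moreover
\begin{align}\label{decomp}
\sum_{i,\xi}a_{i,\xi}^2\,d_{i,\xi}\otimes d_{i,\xi}=\tilde R+K'\kappa^2S^0-E,\qquad\|E\|\lap\tau_*^N.
\end{align}
Here $E$ is the sum of the terms $\zeta_i^2(1-\kappa^2)r_{i,\xi}\,d_{i,\xi}\otimes d_{i,\xi}$ with transversal $\xi$. Note that $K'\kappa^2S^0$ is constant in space.

Step 4: The oscillations. Define $v'=\tilde v+w$, where
\begin{align*}
w=\lambda^{-1}\curl\sum_{i,\xi}a_{i,\xi}\,(\nabla\Phi_i)^TU_{i,\xi}(\lambda\Phi_i).
\end{align*}
Since the exterior derivative commutes with pull-back, $w=w_o+w_c$ with
\begin{align*}
w_o=\sum_{i,\xi}a_{i,\xi}\,\phi_{i,\xi}(\lambda\Phi_i)\,d_{i,\xi},\qquad
w_c=\lambda^{-1}\sum_{i,\xi}\nabla a_{i,\xi}\times(\nabla\Phi_i)^TU_{i,\xi}(\lambda\Phi_i).
\end{align*}
At each time at most twelve terms are present. Hence $\|w_o\|\lap1$, $\|w_c\|\lap\lambda^{-1}$ and $\|\nabla w\|\lap\lambda$. This gives the first two bounds in \eqref{concl}.

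The terms of $w_o$ have pairwise disjoint supports. For terms with the same $i$ this is (M1). Terms with different indices can be present together only if the indices are $i-1$ and $i$, and $|t-t_i|<\tau_*$. At such times $\kappa=0$, so only directions which are tangential at $t_i$ occur. The $\nu(i)$-th components of $\lambda\Phi_{i-1}$ and $\lambda\Phi_i$ coincide, and (M2) applies. Consequently
\begin{align}\label{square}
w_o\otimes w_o=\sum_{i,\xi}a_{i,\xi}^2\,\phi_{i,\xi}^2(\lambda\Phi_i)\,d_{i,\xi}\otimes d_{i,\xi}.
\end{align}

Step 5: The new stress. We have $d_{i,\xi}\cdot\nabla[\phi_{i,\xi}(\lambda\Phi_i)]=0$. By \eqref{decomp} and \eqref{square},
\begin{align*}
\partial_tv'+\dv(v'\otimes v')+\nabla p=\dv(w\otimes w-w_o\otimes w_o-E)+f,
\end{align*}
where
\begin{align*}
f=D_tw+(w\cdot\nabla)\tilde v+\sum_{i,\xi}\bigl(\phi_{i,\xi}^2(\lambda\Phi_i)-1\bigr)\dv\bigl(a_{i,\xi}^2\,d_{i,\xi}\otimes d_{i,\xi}\bigr).
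\end{align*}
The identity shows that $\langle f\rangle=0$. Thus $(v',R')$ is a pair with pressure $p$ for
\begin{align*}
R'=E+w_o\otimes w_o-w\otimes w-\cR f.
\end{align*}
Since $D_t\Phi_i=0$, the field $f$ is a sum of boundedly many terms $F\,g(\lambda\Phi_i)$. In each of them $g$ has mean zero, and $\|\nabla^kF\|\lap\tau_*^{-1}$ for all $k$ by \eqref{ampbd}. Lemma \ref{osc} gives
\begin{align*}
\|R'\|\lap\tau_*^N+\lambda^{-1}+\tau_*^{-1}\lambda^{-1}\lsm\lambda^{-\frac N{N+1}}.
\end{align*}
This proves \eqref{concl}.

Step 6: Locality in time. The numbers $K$, $K'$, $\tau_1$, $\tau$ depend only on $L$ and the fixed parameters. The pair $(\bar v,\bar R)$ at time $t$ is determined by $p$ and by $v(s_i)$ with $|s_i-t|\le\tau_0$. The later steps involve only times within $O(\tau)$ of $t$. This gives the asserted dependence of $v'$ on $v$.

Finally suppose that $p=0$ and $v=0$ for $|t|\ge T$. Then $\bar v$ and $\bar R$ vanish for $|t|\ge T+\tau_0$. Call $t_j$ \emph{idle} if $|t_j|\ge T+\frac12$. For idle $t_j$ take $\psi_j=0$ and $G_j=0$, so that $\tilde v$ and $\tilde R$ vanish for $|t-t_j|\le\tau/2$. At these times use the first line of \eqref{amp} for all $\xi$. If $t_i$ and $t_{i+1}$ are both idle, put $a_{i,\xi}=0$. The supports remain disjoint, and \eqref{decomp} still holds with another function of time in place of $K'\kappa^2$. The rest of the proof is unchanged, and $v'=0$ for $|t|\ge T+1$.
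\end{proof}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
Step 1: Parameters. We may assume $\beta<1$. Choose $\sigma\in(s,\frac13)$ such that $\delta=\beta(1-\sigma)-2\sigma>0$. Then choose $\alpha>0$ so small that
\begin{align}\label{par1}
2\sigma\alpha<\delta,\qquad s(1+\alpha)(1-\sigma)<\sigma(1-s).
\end{align}
Since $2\sigma<1-\sigma$, we can choose $b$ and $N$ with
\begin{align}\label{par2}
2\sigma\alpha<\frac{bN}{N+1}<b<(1-\sigma)\alpha.
\end{align}

For Theorem \ref{t1}, we may assume by approximation that $e$ is smooth. We extend $p$ and $e$ to be constant in time for $t\le0$ and for $t\ge1$, and put $a_0=(e/3-p)^{1/2}$. For Theorem \ref{t2}, we put $p=0$, fix any $\beta\in(\frac{2s}{1-s},1)$, and take a nonzero $a_0=a_0(t)\in C_c^\infty(\R)$. In both cases $a_0\in C^\beta(\R\times\T^3)$, and $a_0^2+p$ depends only on $t$.

We shall construct pairs $(v_q,R_q)$ on $\R\times\T^3$, with pressure $p$, such that
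\begin{align}\label{ind}
\|v_q\|\le M,\qquad\|\nabla v_q\|\le L_q^{1-\sigma},\qquad\|R_q\|\le L_q^{-2\sigma}.
\end{align}
Here $L_{q+1}=\lceil L_q^{1+\alpha}\rceil$, the integer $L_0$ is large, and $M\ge1$ is independent of $L_0$.

Step 2: The first pair. Fix $b_0>0$ with $(1+2b_0)\frac{2\sigma}{1-\sigma}<\beta$. Let $L$ be a large integer and $\lambda=\lceil L^{b_0}\rceil$. Let $a$ be the space-time mollification of $a_0$ at scale $1/L$. Define
\begin{align*}
v_0=(L\lambda)^{-1}\curl\sum_{j=1}^3a\,U_{0,e_j}(L\lambda x),\qquad
w_o=a\sum_{j=1}^3\phi_{0,e_j}(L\lambda x)\,e_j.
\end{align*}
By (M1) and $\nabla p=-\nabla a_0^2$, we obtain a pair with pressure $p$ by setting
\begin{align*}
R_0={}&(a_0^2-a^2)I+w_o\otimes w_o-v_0\otimes v_0\\
&-\cR\Bigl(\partial_tv_0+\sum_{j=1}^3\bigl(\phi_{0,e_j}^2(L\lambda x)-1\bigr)\partial_j(a^2)\,e_j\Bigr).
\end{align*}
In the variables $(Lt,Lx)$ all derivatives of $a$ of positive order are $O(L^{-\beta})$, and so is $a-a_0$. Lemma \ref{osc}, applied in these variables with $\Phi(x)=x$, gives $\|R_0\|\lap L^{-\beta}$. Also $\|v_0\|\le C$ and $\|\nabla v_0\|\le CL^{1+b_0}$. So for large $L$, \eqref{ind} holds with $q=0$, $M=C+1$ and
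\begin{align*}
L_0=\lceil L^{(1+2b_0)/(1-\sigma)}\rceil.
\end{align*}
Moreover $\langle|v_0|^2\rangle\to3\langle a_0^2\rangle$ uniformly in time as $L\to\infty$.

Step 3: Iteration. Assume \eqref{ind}, and write $L=L_q$ in this step. Let $p^\flat$ be the space-time mollification of $p$ at scale $L^{\sigma-1}$. Then $(v_q,R_q+(p-p^\flat)I)$ is a pair with pressure $p^\flat$. We pass to $\T_L$ by evaluating all fields at $(L^{\sigma-1}t,x/L)$, multiplying velocities by $L^\sigma$, and multiplying stresses and pressures by $L^{2\sigma}$. This preserves \eqref{ER}. In the new variables,
\begin{align*}
\|p-p^\flat\|\lsm L^{-\delta},\qquad\|\partial_t^j\nabla^kp^\flat\|\lsm L^{-\delta-\sigma k}\quad(j+k\ge1).
\end{align*}
Hence \eqref{phyp} and \eqref{vhyp} hold with $V=ML^\sigma$ and with constants $C_{j,k}$ independent of $q$. Apply Proposition \ref{stage}, add $(p^\flat-p)I$ to the new stress, and scale back. We get a pair $(v_{q+1},R_{q+1})$ with pressure $p$ such that
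\begin{gather*}
\|v_{q+1}-v_q\|\lap L^{-\sigma},\qquad\|\nabla v_{q+1}\|\lap L^{1-\sigma+b},\\
\|R_{q+1}\|\lap L^{-2\sigma}\bigl(L^{-\frac{bN}{N+1}}+L^{-\delta}\bigr).
\end{gather*}
If $L_0$ is large, the sum of the increments is at most $1$. Then \eqref{par1} and \eqref{par2} give \eqref{ind} for $q+1$.

Step 4: The limit. By interpolation,
\begin{align*}
\|v_{q+1}-v_q\|_s\lap L_q^{-\sigma(1-s)+s(1+\alpha)(1-\sigma)},
\end{align*}
where now $\lap$ refers to $L_q$. The exponent is negative by \eqref{par1}. So $v_q$ converges in $L^\infty_tC^s_x$ to a continuous field $u$. Since $R_q\to0$, the pair $(u,p)$ solves \eqref{euler}. Let $u_\ell$ be the spatial mollification of $u$ at scale $\ell$. As $u\otimes u+pI\in L^\infty_tC^s_x$, the equation gives $\|\partial_tu_\ell\|\lsm\ell^{s-1}$. Also $\|u-u_\ell\|\lsm\ell^s$. Taking $\ell=|t-t'|$ shows that $u\in C^s(\R\times\T^3)$.

As $L_0\to\infty$ we have $\|u-v_0\|\to0$, so $\langle|u|^2\rangle\to3\langle a_0^2\rangle$ uniformly. In the setting of Theorem \ref{t1} this limit is $e$, which proves the existence statement. In the setting of Theorem \ref{t2} it shows that $u\ne0$. If we use the last assertion of Proposition \ref{stage}, the support in time grows by at most $\sum_qL_q^{\sigma-1}<\infty$ on each side. This proves Theorem \ref{t2}.

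For non-uniqueness, take two smooth admissible profiles within $\eps/2$ of $e$ which agree for $t\le\frac12$ and differ at $t=1$. Run the two constructions with the same parameters. The first velocities agree for $t\le\frac12-\frac1L$, with $L$ as in Step 2. By locality in time, the limits agree for $t\le\frac12-\frac1L-\sum_qL_q^{\sigma-1}$. For large $L$ this includes $t\le\frac14$, while the two energies differ at $t=1$.
\end{proof}

\section{Rigidity and counterexamples}
In this section $u_\ell$ and $p_\ell$ denote spatial mollifications at scale $\ell$, and we may assume $s<1$. Put $r_\ell=(u\otimes u)_\ell-u_\ell\otimes u_\ell$. If $u\in L^\infty_tC^s_x$, then as in \cite{CET},
\begin{align}\label{cet}
\partial_tu_\ell+(u_\ell\cdot\nabla)u_\ell=-\nabla p_\ell-\dv r_\ell,\qquad
\|r_\ell\|\lsm\ell^{2s},\quad\|\nabla u_\ell\|\lsm\ell^{s-1}.
\end{align}

\begin{proof}[Proof of Theorem \ref{t3}]
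We apply the commutator argument of \cite{CET} to an arbitrary function of position and velocity. Let $\varphi(x,\xi)$ be smooth on $\T^3\times\R^3$. By \eqref{cet} and $\dv u_\ell=0$,
\begin{align}\label{renorm}
\frac d{dt}\int\varphi(x,u_\ell)\,dx=\int\bigl(u_\ell\cdot\nabla_x\varphi-\nabla p_\ell\cdot\nabla_\xi\varphi\bigr)(x,u_\ell)\,dx+O(\ell^{3s-1}).
\end{align}
The error term comes from integrating $\nabla_\xi\varphi(x,u_\ell)\cdot\dv r_\ell$ by parts. It tends to zero because $s>\frac13$. Let $m_t$ be the image of the Lebesgue measure under $x\mapsto(x,u(t,x))$. In the limit $\ell\to0$ we find
\begin{align*}
\partial_tm+\dv_x(\xi\,m)-\dv_\xi(\nabla p\,m)=0.
\end{align*}
The vector field $(\xi,-\nabla p)$ is Lipschitz, and $m_t$ is a weakly continuous family of finite measures with uniformly compact support. Such a solution of the continuity equation is the image of $m_0$ under the flow of the vector field \cite[\S8.1]{AGS}. So $m_t$ is also the image of the Lebesgue measure under $y\mapsto(X(t,y),\dot X(t,y))$. Comparing first marginals shows that $X(t,\cdot)$ preserves measure. Comparing supports shows that the range of $(X,\dot X)$ is the graph of $u(t)$.
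\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Testing \eqref{poisson} with $\cos x_1$ gives
\begin{align}\label{gid}
g(t)=-2\langle u_1^2\cos x_1\rangle.
\end{align}

\underline{Proof of (1)}. We follow the proof of the regularity of the energy in \cite{I23}. Put $g_\ell(t)=-2\langle(u_\ell)_1^2\cos x_1\rangle$. The bound on $r_\ell$ gives $|g-g_\ell|\lsm\ell^{2s}+\ell\lsm\ell^{2s}$. The identity \eqref{renorm} is valid for every $s$. With $\varphi=\xi_1^2\cos x_1$, and since $\nabla p$ is bounded, it gives $|g_\ell'|\lsm\ell^{3s-1}$. Hence
\begin{align*}
|g(t)-g(t')|\lsm\ell^{2s}+|t-t'|\,\ell^{3s-1}.
\end{align*}
Now take $\ell=|t-t'|^{1/(1-s)}$.

\underline{Proof of (2)}. By Theorem \ref{t3} and \eqref{gid}, $g(t)=-2\langle\dot X_1^2\cos X_1\rangle$, where the mean is taken in $y$. Put $h(y)=u_1(0,y)$ and
\begin{align*}
F(t)=-2\bigl\langle h^2\cos(y_1+th)\bigr\rangle.
\end{align*}
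This is an entire function of $t$. By \eqref{newton},
\begin{align*}
|X_1-y_1-th|+|\dot X_1-h|\le2\int_0^t|g|,\qquad\text{and so}\qquad|g(t)-F(t)|\lsm\int_0^t|g|.
\end{align*}
Since $g=0$ on $[0,\frac12]$, the function $F$ vanishes there, and therefore everywhere. Gronwall's inequality now gives $g\equiv0$.
\end{proof}

\end{document}
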